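# Frequent hypercyclicity is not preserved by direct sums or inverses, even on Hilbert space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an invertible, chaotic, topologically mixing and frequently hypercyclic operator $T$ on $\ell^2$ such that neither $T\oplus T$ nor $T^{-1}$ is frequently hypercyclic. This solves the $T\oplus T$ problem of Bayart and Grivaux and settles their inverse problem on Hilbert space. More generally, on every Banach space with a symmetric basis, one can prescribe independently how many copies of $T$, and how many copies of $T^{-1}$, have a frequently hypercyclic direct sum. In contrast, the existence of an ergodic measure with full support always passes to direct sums.

## 1. Introduction

Let $T$ be a bounded operator on a separable Banach space $X$. A vector $x$ is *hypercyclic* if its orbit is dense. It is *frequently hypercyclic* if $\{n\ge0:T^nx\in U\}$ has positive lower density for every non-empty open set $U$. Replacing lower density by upper density gives *$\mathcal U$-frequent hypercyclicity*. The operator has one of these properties if some vector does.

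The operator is *chaotic* if it is hypercyclic and has dense periodic vectors. It is *mixing* if, for all non-empty open sets $U,U'$, we have $T^nU\cap U'\ne\emptyset$ for all large $n$. We write $T^{\oplus n}$ for the direct sum of $n$ copies of $T$.

When they introduced frequent hypercyclicity, Bayart and Grivaux [1] asked two basic questions about a frequently hypercyclic operator $T$.

1. Is $T\oplus T$ frequently hypercyclic? ([1, Question 4.9]; see also [7].)
2. If $T$ is invertible, is $T^{-1}$ frequently hypercyclic?

### Previous results

For ordinary hypercyclicity, the first question was answered negatively by De la Rosa and Read [5], and on classical spaces by Bayart and Matheron [3]. Those examples are not frequently hypercyclic: Grosse-Erdmann and Peris [10] proved that $T\oplus T$ is hypercyclic whenever $T$ is frequently hypercyclic. Ernst, Esser and Menet [6] proved that $\mathcal U$-frequent hypercyclicity passes from $T$ to every $T^{\oplus n}$.

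Bayart, Grivaux, Matheron and Menet [2, Theorem 4.2] found two *different* frequently hypercyclic weighted shifts on $c_0$ whose direct sum is not $\mathcal U$-frequently hypercyclic. They describe Question 1 as one of the most intriguing open problems on frequent hypercyclicity. To our knowledge, no counterexample to it was known on any space.

For the second question, Bayart and Ruzsa [4] proved that $T^{-1}$ is always $\mathcal U$-frequently hypercyclic. Menet showed that $\mathcal U$-frequent hypercyclicity does not pass to inverses on $\ell^p$ [12]. He then answered Question 2 negatively on $\ell^1$ [13]. His construction is specific to $\ell^1$, and to our knowledge the question remained open on all reflexive spaces.

### New results

**Theorem A.** *There is an invertible, chaotic, mixing and frequently hypercyclic operator $T$ on $\ell^2$ such that neither $T\oplus T$ nor $T^{-1}$ is frequently hypercyclic.*

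By [6] and [4], both $T\oplus T$ and $T^{-1}$ are necessarily $\mathcal U$-frequently hypercyclic. Theorem A is the case $(d_+,d_-)=(1,0)$ of the following result.

**Theorem B.** *Let $X$ be an infinite-dimensional real or complex Banach space with a symmetric basis, for instance $\ell^p$ $(1\le p<\infty)$ or $c_0$. Let $d_+,d_-\in\{0,1,2,\dots\}\cup\{\infty\}$, not both zero. There is an invertible, chaotic and mixing operator $T$ on $X$ such that, for every integer $n\ge1$,*

- *$T^{\oplus n}$ is frequently hypercyclic if and only if $n\le d_+$;*
- *$(T^{-1})^{\oplus n}$ is frequently hypercyclic if and only if $n\le d_-$.*

*Moreover, if $n>d_+$, then no $n$-tuple of frequently hypercyclic vectors of $T$ is even hypercyclic for $T^{\oplus n}$.*

Taking $d_+=2$ shows that Furstenberg's theorem on weak mixing has no analogue here: $T\oplus T$ can be frequently hypercyclic while $T\oplus T\oplus T$ is not. This disproves the statement announced in the preprint [15].

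Call an operator *ergodic* if it has an ergodic invariant Borel probability measure with full support. Ergodic operators are frequently hypercyclic by Birkhoff's theorem. For them, Question 1 has a positive answer.

**Theorem C.** *The direct sum of two ergodic operators on separable Banach spaces is ergodic.*

### The idea

Consider Theorem A. We prescribe the orbit of one vector $x$. Time is cut into blocks whose length $P$ grows very slowly. In the middle of each block, the orbit of $x$ shadows a periodic orbit, and this makes $x$ frequently hypercyclic. Near the ends of the block, the orbit is exponentially large in $P$.

Each large power of $2$ is the block length over a very long range of times. Hence, for each large $|k|$, the orbits of $x$ and $T^kx$ are completely out of phase over some such range. We deduce that every frequently hypercyclic vector has the form $\varphi(T)x$, up to a harmless error, with $\varphi$ holomorphic near the unit circle.

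The operator $\varphi(T)$ need not be bounded, but there is a functional $f$ for which $f\circ\varphi(T)$ always is. Given two such vectors $\varphi(T)x$ and $\psi(T)x$, the identity $\psi\varphi=\varphi\psi$ produces a non-zero functional that is bounded on their joint orbit.

Prescribing an orbit through a triangular change of basis is Read's method [14]. Commutativity was used as an obstruction to hypercyclicity of $T\oplus T$ in [5, 3]. Our finite cyclic blocks are inspired by the operators of C-type [11, 9, 13]. The proof of Theorem B uses no results from these papers.

## 2. The construction

After renorming $X$, we may assume that its basis $(\mathbf e_\iota)$ is normalized, and that permutations of coordinates and multiplications of coordinates by unimodular scalars are isometries. We may then index the basis by any countably infinite set. Coordinate projections are contractions, and $\|\cdot\|_\infty\le\|\cdot\|\le\|\cdot\|_1$. In particular, a linear map $K$ from the finitely supported vectors to $X$, or to the scalars, satisfies
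$$\|K\|\le\sum_\iota\|K\mathbf e_\iota\|. \tag{2.1}$$
All intervals below are intervals of integers.

### 2.1. Stages, blocks and weights

For $\ell\ge4$ put
$$P_\ell=2^\ell,\qquad a_\ell=2^{\ell^2}.$$
We call $[a_\ell,a_{\ell+1})$ *stage $\ell$*. It is partitioned into *blocks* $[qP_\ell,(q+1)P_\ell)$. The *label* of this block is the unique $j\ge1$ with $q\equiv2^{j-1}\pmod{2^j}$. Its *valley* is
$$\big[(q+\tfrac7{16})P_\ell,\ (q+\tfrac9{16})P_\ell\big).$$
Let $\partial$ be the set of all first and last elements of blocks. Let $A$ be the union of $\{0\}$ and all the valleys. For $n\ge0$ put
$$D(n)=\operatorname{dist}(n,A),\qquad \omega(n)=\frac{2^{D(n)}}{1+n}.$$

**Lemma 2.1.**

(a) *We have $\frac14\le\omega(n+1)/\omega(n)\le2$ and $D(n)=o(n)$.*

(b) *For $0<\varepsilon\le1$, we have $\sum_{b\in\partial}(1+b)^3\omega(b)^{-\varepsilon}<\infty$.*

(c) *For $j,Q\ge1$, let $F(j,Q)$ be the set of multiples of $Q$ lying in valleys of blocks with label $j$. Then $F(j,Q)$ has natural density $2^{-j-3}/Q$.*

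*Proof.* (a) The function $D$ is $1$-Lipschitz, and on stage $\ell$ it is at most $P_\ell=o(a_\ell)$.

(b) If $b\in\partial$ lies in stage $\ell$, then $D(b)\ge\frac7{16}\cdot\frac{P_\ell}2\ge P_\ell/8$. So stage $\ell$ contributes at most $a_{\ell+1}^5\,2^{-\varepsilon P_\ell/8}$, which is summable in $\ell$.

(c) A valley of stage $\ell$ contains $P_\ell/(8Q)+O(1)$ multiples of $Q$. Exactly one of any $2^j$ consecutive blocks of that stage has label $j$. So an initial segment $J$ of stage $\ell$ contains
$$2^{-j-3}|J|/Q+O_j(|J|/P_\ell+P_\ell)$$
elements of $F(j,Q)$. Summing over the stages that meet $[0,N]$ gives a total error $o(N)$, since $P_\ell\to\infty$ and $\sum_{\ell'\le\ell}P_{\ell'}=o(a_\ell)$. ∎

Let $L=L_+\sqcup L_-$ be a finite or countable set with $|L_\pm|=d_\pm$. Put $\sigma_s=\pm1$ for $s\in L_\pm$. For $s\in L$ and $n\in\mathbb Z$ define
$$w_{s,n}=\begin{cases}\omega(|n|)&\text{if }\sigma_sn\ge0,\\ 1+|n|&\text{if }\sigma_sn<0,\end{cases}\qquad \overline w(n)=\max\{\omega(|n|),1+|n|\}.$$
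Then
$$w_{s,0}=1,\qquad \frac14\le\frac{w_{s,n+1}}{w_{s,n}}\le4,\qquad \frac1{1+|n|}\le w_{s,n}\le\overline w(n)=2^{o(|n|)}. \tag{2.2}$$
For Theorem A, the set $L=L_+$ is a singleton, and the index $s$ can be ignored.

### 2.2. The algebraic model

Fix a sequence $(s(i))_{i\ge1}$ in $L$ that takes each value infinitely often.

Call a scalar *rational* if its real and imaginary parts are rational. List all finitely supported families of rational scalars indexed by $(s,i,k)\in L\times\{1,2,\dots\}\times\mathbb Z$ as $\gamma^{(1)},\gamma^{(2)},\dots$. Allowing repetitions, we arrange that $\gamma^{(j)}_{s,i,k}=0$ for $i>j$.

The construction depends on two strictly increasing sequences of integers $(r_i)_{i\ge1}$ and $(N_i)_{i\ge1}$, chosen in §2.3, with
$$r_i\ge2,\qquad N_i\in\{a_\ell:\ell\ge5\},\qquad N_i>r_i+1. \tag{2.3}$$
Put $I_i=[-r_i^2,r_i^2]$ and $Q_i=|I_i|=2r_i^2+1$.

Let $V$ be the vector space with Hamel basis
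$$x_{s,n}\quad(s\in L,\ n\in\mathbb Z),\qquad u_{i,k}\quad(i\ge1,\ k\in\mathbb Z/Q_i\mathbb Z).$$
Define a linear bijection $T$ of $V$ by
$$Tx_{s,n}=x_{s,n+1},\qquad Tu_{i,k}=u_{i,k+1}.$$
The *targets* are the periodic vectors
$$y_{s,j}=\sum_{i\le j}\sum_k\gamma^{(j)}_{s,i,k}u_{i,k}.$$
Let $\chi_{s,j}(n)=1$ if $\sigma_sn\ge N_j$ and $\sigma_sn$ lies in a block with label $j$. Otherwise let $\chi_{s,j}(n)=0$. Put
$$z_{s,n}=\sum_{j\ge1}\chi_{s,j}(n)\,T^ny_{s,j}.$$
This sum has at most one non-zero term.

For $k\in I_i$ put $v_{i,k}=2^{|k|-i}$. Define vectors $e_{s,n}$ and $g_{i,k}$ of $V$ by
$$x_{s,n}=w_{s,n}e_{s,n}+z_{s,n},\qquad u_{i,k}=v_{i,k}g_{i,k}+\mathbf 1_{|k|\le r_i}\,x_{s(i),k}\quad(k\in I_i). \tag{2.4}$$
Extend $v_{i,k}$ and $g_{i,k}$ to all $k\in\mathbb Z$ with period $Q_i$.

*The vectors $e_{s,n}$ and $g_{i,k}$ $(k\in I_i)$ form a Hamel basis of $V$.* To see this, give $u_{i,k}$ level $2i-1$. Give $x_{s,n}$ level $2j$ if $\chi_{s,j}(n)=1$, and level $0$ if there is no such $j$. By (2.3), only labels $j<i$ occur in $z_{s,n}$ when $|n|\le r_i+1$. So each new vector is a non-zero multiple of the corresponding old vector, plus a combination of old vectors of strictly lower level. The change of basis is therefore triangular and invertible.

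We identify the new basis with the symmetric basis of $X$, so that $V$ becomes the dense subspace of finitely supported vectors. **All norms and coordinates refer to this new basis.** We write $e^*_{s,n}$ for the coordinate functional of $e_{s,n}$. Let $\pi$ be the coordinate projection onto the closed span of all the $e_{s,n}$, and let $\pi_i$ be the coordinate projection onto $\operatorname{span}\{g_{i,k}:k\in I_i\}$.

Induction on $i$ in (2.4) gives the following facts.

**(S1)** The vectors $u_{i,k}$ and $T^my_{s,i}$ involve only the $g_{i',k'}$ with $i'\le i$ and the $e_{s',n}$ with $|n|\le r_i$. Their coordinates depend only on $r_1,N_1,\dots,r_{i-1},N_{i-1},r_i$.

**(S2)** If $|n|\le r_i+1$, then $\pi_{i'}x_{s,n}=0$ for all $i'\ge i$.

### 2.3. Choice of parameters

Put $M_0=1$ and $Q_0=2$. For $i\ge1$ put
$$M_i=1+\sum_{j\le i}\sum_{s\in L}\max_{m\in\mathbb Z}\|T^my_{s,j}\|_1,\qquad \partial_i=\partial\cap[N_i-1,\infty),\qquad \eta_i=M_i\sum_{b\in\partial_i}\frac1{\omega(b)}.$$
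The number $M_i$ is finite, since the targets are periodic and only finitely many of those in the sum are non-zero. By (S1), it is determined before $N_i$ is chosen.

Choose $r_1,N_1,r_2,N_2,\dots$ in this order, each so large that (2.3) holds and
$$r_i\ge i^2,\qquad M_{i-1}+\max_{|n|\le r_i+1}\overline w(n)\le2^{r_i/2},\qquad 2^{i+1-r_i/2}\le2^{-i}10^{-Q_{i-1}}, \tag{2.5}$$
$$N_i>M_i,\qquad \eta_i\le2^{-i}10^{-Q_i}. \tag{2.6}$$
This is possible by (2.2) and Lemma 2.1(b).

For all $s\in L$ and $m\in\mathbb Z$, these choices give
$$\max\{w_{s,n},\ \|x_{s,n}\|_1,\ \|T^mz_{s,n}\|_1\}\le2^{r_i/2}\qquad(|n|\le r_i+1), \tag{2.7}$$
$$\|T^mz_{s,n}\|_1\le|n|\qquad(n\in\mathbb Z). \tag{2.8}$$
For (2.8), note that $\chi_{s,j}(n)=1$ implies $|n|\ge N_j>M_j$.

### 2.4. Boundedness and invertibility

Define a weighted permutation $S$ of the basis by
$$Se_{s,n}=\frac{w_{s,n+1}}{w_{s,n}}e_{s,n+1},\qquad Sg_{i,k}=\frac{v_{i,k+1}}{v_{i,k}}g_{i,k+1}.$$
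Then $\|S\|\le4$ and $\|S^{-1}\|\le4$. From (2.4) we obtain
$$(T^m-S^m)e_{s,n}=\sum_{j\ge1}\frac{\chi_{s,j}(n+m)-\chi_{s,j}(n)}{w_{s,n}}\,T^{n+m}y_{s,j}\qquad(m\in\mathbb Z), \tag{2.9}$$
$$(T-S)g_{i,k}=\frac{\mathbf 1_{|k+1|\le r_i}-\mathbf 1_{|k|\le r_i}}{v_{i,k}}\,x_{s(i),k+1}\qquad(k\in I_i). \tag{2.10}$$

If $\chi_{s,j}(n+1)\ne\chi_{s,j}(n)$, then $\sigma_sn\in\partial_j$. Together with (2.2), this gives the following.

**(J)** If $\chi_{s,j}(n+m)\ne\chi_{s,j}(n)$, there is $b\in\partial_j$ with $|n-\sigma_sb|\le|m|$. For such a $b$, we have $1/w_{s,n}\le4^{|m|}/\omega(b)$.

**Lemma 2.2.** *The map $T$ extends to an invertible operator on $X$ with $\|T\|\le5$. Moreover,*
$$\|\pi_i(T^m-S^m)\|\le1\qquad(i\ge1,\ 0\le m\le Q_i). \tag{2.11}$$

*Proof.* On $V$ we have $T-S=\sum_iK_i'+\sum_jK_j''$. Here $K'_i$ acts on the $g_{i,k}$ by (2.10), $K''_j$ acts on the $e_{s,n}$ by the $j$-th term of (2.9) with $m=1$, and both vanish on the remaining basis vectors.

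Only $k=r_i$ and $k=-r_i-1$ contribute in (2.10). So (2.1) and (2.5)–(2.7) give
$$\|K'_i\|\le2^{i+1-r_i/2}\le2^{-i}10^{-Q_{i-1}},\qquad \|K''_j\|\le\eta_j\le2^{-j}10^{-Q_j}.$$
Hence $\|T-S\|\le1/50<1/\|S^{-1}\|$, which proves the first assertion.

By (S2), $\pi_iK'_{i'}=0$ for $i'\le i$. By (S1), $\pi_iK''_j=0$ for $j<i$. Therefore $\|\pi_i(T-S)\|\le2\cdot10^{-Q_i}$. Since $\pi_i$ commutes with $S$,
$$\pi_i(T^m-S^m)=\sum_{h=0}^{m-1}S^{m-1-h}\,\pi_i(T-S)\,T^h.$$
The norm of the right-hand side is at most $2m\,5^{m-1}10^{-Q_i}$, which is at most $1$ when $m\le Q_i$. ∎

### 2.5. Time reversal

Repeat the construction with $-\sigma_s$ in place of $\sigma_s$ and $\gamma^{(j)}_{s,i,-k}$ in place of $\gamma^{(j)}_{s,i,k}$, keeping the same $r_i$ and $N_i$. Mark the resulting objects with tildes.

The linear map $x_{s,n}\mapsto\tilde x_{s,-n}$, $u_{i,k}\mapsto\tilde u_{i,-k}$ conjugates $T^{-1}$ to $\tilde T$. It sends $y_{s,j}$ to $\tilde y_{s,j}$ and $z_{s,n}$ to $\tilde z_{s,-n}$. Hence it sends $e_{s,n}$ to $\tilde e_{s,-n}$ and $g_{i,k}$ to $\tilde g_{i,-k}$. It is thus an isometry for both $\|\cdot\|$ and $\|\cdot\|_1$, so $\tilde M_i=M_i$ and (2.5)–(2.6) still hold.

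Therefore *$T^{-1}$ is isometrically conjugate to an operator of the same form as $T$, with $L_+$ and $L_-$ exchanged.* It suffices to prove the assertions of Theorem B that concern $T$.

## 3. Frequent hypercyclicity, mixing and chaos

**Proposition 3.1.** *The operator $T$ is mixing and chaotic, and $T^{\oplus d}$ is frequently hypercyclic for every integer $1\le d\le d_+$.*

*Proof.* **Periodic vectors.** Let $E$ be the set of rational linear combinations of the $u_{i,k}$. It consists of periodic vectors and is invariant under $T^{\pm1}$. Fix $s$ and $n$. If $s(i)=s$ and $r_i\ge|n|$, then (2.4) gives
$$\|u_{i,n}-x_{s,n}\|=2^{|n|-i}.$$
Letting $i\to\infty$ shows that $x_{s,n}\in\overline E$. Hence $\overline E\supset V$, and $E$ is dense.

**Frequent hypercyclicity.** If $s\in L_+$, and $n\ge N_j$ lies in the valley of a block with label $j$, then
$$T^nx_{s,0}=x_{s,n}=T^ny_{s,j}+\frac{e_{s,n}}{1+n}. \tag{3.1}$$
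Let $s_1,\dots,s_d\in L_+$ be distinct. Every element of $E^d$ equals $(y_{s_1,j},\dots,y_{s_d,j})$ for some $j$. Let $Q$ be a common period of its entries. By (3.1), the orbit of $(x_{s_1,0},\dots,x_{s_d,0})$ converges to this element along $F(j,Q)$, which has positive density by Lemma 2.1(c). Since $E^d$ is dense, $(x_{s_1,0},\dots,x_{s_d,0})$ is frequently hypercyclic for $T^{\oplus d}$.

**Mixing.** This property passes to inverses, so by §2.5 we may assume that there is some $s\in L_+$. Let $y,y'\in E$ have common period $Q$. Choose labels $j$ and $j_0,\dots,j_{Q-1}$ with
$$y_{s,j}=y,\qquad y_{s,j_h}=T^{-h}y'\quad(0\le h<Q).$$
Put $j^*=\max_hj_h$ and $C=2^{j^*+3}$.

Let $m$ be large. Let $\ell$ be its stage, put $P=P_\ell$, and let $h$ be the residue of $m$ modulo $Q$. The interval $[m+P,m+CP]$ lies within stages $\ell$ and $\ell+1$, so it contains $2^{j^*}$ consecutive blocks of one of these stages. It therefore contains the valley $J$ of a block with label $j_h$, and $|J|\ge P/8$.

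The interval $J-m$ is contained in $[P,CP]$. Since $F(j,Q)$ has a natural density $\delta>0$, this interval contains $\delta|J|+o(P)$ elements of $F(j,Q)$. So for large $m$ we can choose $n\in F(j,Q)$ with $n+m\in J$. By (3.1),
$$\|x_{s,n}-y\|\le1/P,\qquad \|T^mx_{s,n}-y'\|=\|x_{s,n+m}-T^{n+m}y_{s,j_h}\|\le1/P.$$
As $P\to\infty$ with $m$ and $E$ is dense, $T$ is mixing. In particular it is hypercyclic, and hence chaotic. ∎

## 4. Two estimates

The first estimate says that $T^m$ and $S^m$ differ by a bounded amount on distant $e$-coordinates.

**Lemma 4.1.** *If $\xi\in\pi X$, $s\in L$, $m\ge1$ and $q\ge m/2$, then*
$$\big|e^*_{s,q}\big((T^m-S^m)\xi\big)\big|\le\|\xi\|.$$

*Proof.* Apply $e^*_{s,q}$ to formula (2.9) for $e_{s',n}$. By (S1), the $j$-th term contributes only if $r_j\ge q$, and in that case $m\le2r_j\le Q_j$.

For given $s'$ and $b$, there are $2m+1$ integers $n$ with $|n-\sigma_{s'}b|\le m$. So (J), the definition of $M_j$ and (2.6) give
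$$\sum_{s',n}\big|e^*_{s,q}\big((T^m-S^m)e_{s',n}\big)\big|\le\sum_{j:\,Q_j\ge m}(2m+1)4^m\eta_j\le\sum_j2^{-j}(2Q_j+1)4^{Q_j}10^{-Q_j}\le1.$$
The result follows because $\|\xi\|_\infty\le\|\xi\|$. ∎

The second estimate provides a functional whose orbit grows slowly in both directions. Fix $s_0\in L$ and put
$$f=e^*_{s_0,0}.$$
By (2.4) and (2.8), for all $s$, $i$ and $n\in\mathbb Z$,
$$|f(x_{s,n})|\le1+|n|,\qquad |f(u_{i,n})|\le1+|n|. \tag{4.1}$$
The second bound uses that the representative of $n$ modulo $Q_i$ in $I_i$ has absolute value at most $|n|$.

**Lemma 4.2.** *For every $0<\varepsilon\le1/2$ there is a constant $C_\varepsilon$ such that*
$$\|f\circ T^m\|\le C_\varepsilon(1+|m|)^2\,4^{\varepsilon|m|}\qquad(m\in\mathbb Z).$$

*Proof.* By (2.1), it suffices to bound the sum of $|f\circ T^m|$ over the basis vectors.

*The vectors $e_{s,n}$.* First,
$$\sum_{s,n}|f(S^me_{s,n})|=1/w_{s_0,-m}\le1+|m|.$$
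Next, if $b\in\partial$ and $|n-\sigma_sb|\le|m|$, then (2.2) gives
$$\frac1{w_{s,n}}\le\min\Big\{1+|n|,\ \frac{4^{|m|}}{\omega(b)}\Big\}\le(1+b)(1+|m|)\,4^{\varepsilon|m|}\,\omega(b)^{-\varepsilon}.$$
If $b\in\partial_j$, then both $j$ and $M_j$ are at most $N_j\le1+b$. Hence $\sum_{j:\,b\in\partial_j}M_j\le(1+b)^2$. By (2.9) and (J),
$$\sum_{s,n}\big|f\big((T^m-S^m)e_{s,n}\big)\big|\le(2|m|+1)(1+|m|)\,4^{\varepsilon|m|}\sum_{b\in\partial}(1+b)^3\omega(b)^{-\varepsilon}.$$
The last sum is finite by Lemma 2.1(b).

*The vectors $g_{i,k}$, $k\in I_i$.* We have
$$T^mg_{i,k}=2^{i-|k|}\big(u_{i,k+m}-\mathbf 1_{|k|\le r_i}\,x_{s(i),k+m}\big).$$
If $|k|+|m|\le r_i$, this is a multiple of $g_{i,k+m}$, so $f$ vanishes on it. Otherwise $2^{-|k|}\le2^{-|k|/2}\,2^{\varepsilon(|m|-r_i)}$. By (4.1),
$$\sum_{i,k}|f(T^mg_{i,k})|\le2(1+|m|)\,2^{\varepsilon|m|}\sum_{i\ge1}2^{i-\varepsilon r_i}\sum_{k\in\mathbb Z}(1+|k|)2^{-|k|/2}.$$
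Both sums are finite, the first because $r_i\ge i^2$. ∎

## 5. Vectors that return frequently to a ball

Let $\mathcal O$ be the set of Laurent series $\varphi(\zeta)=\sum_{n\in\mathbb Z}c_n\zeta^n$, with coefficients in the scalar field, such that $|c_n|=O(\rho^{|n|})$ for some $0<\rho<1$. Each such series defines a holomorphic function on an annulus around the unit circle. By the identity theorem, $\mathcal O$ is a commutative integral domain.

By (2.2) and (2.8), $\|x_{s,n}\|\le\overline w(n)+|n|=2^{o(|n|)}$. So for $\varphi\in\mathcal O$ the series
$$\varphi\cdot x_s:=\sum_{n\in\mathbb Z}c_nx_{s,n}$$
converges absolutely in $X$.

For $h\in X$ put
$$|h|_Y=\sup_{m\in\mathbb Z}\|\pi T^mh\|_\infty,\qquad Y=\{h\in X:|h|_Y<\infty\}.$$
Then $Y$ is a linear subspace. If $h=\sum_ih_i$ converges in $X$, then $|h|_Y\le\sum_i|h_i|_Y$.

The following rigidity statement is the heart of the proof.

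**Proposition 5.1.** *Assume that $L_+$ is finite. Let $\xi\in X$, and suppose that for some $R>0$ the set*
$$G=\{m\ge0:\|T^m\xi\|\le R\}$$
*has positive lower density. Then there are $\varphi_s\in\mathcal O$ $(s\in L_+)$ such that*
$$\xi-\sum_{s\in L_+}\varphi_s\cdot x_s\in Y.$$

*Proof.* **Step 1: the $g$-coefficients are very small.** Write
$$\pi_i\xi=\sum_{k\in I_i}\beta_{i,k}v_{i,k}g_{i,k}.$$
The $g_{i,k+m}$-coordinate of $S^m\xi$ is $\beta_{i,k}v_{i,k+m}$. By (2.11),
$$|\beta_{i,k}|\,v_{i,k+m}\le R+\|\xi\|\qquad(m\in G\cap[0,Q_i)).$$

There is $\delta>0$ such that $|G\cap[0,Q_i)|\ge\delta Q_i$ for all large $i$. Fix such an $i$ and some $k\in I_i$. As $m$ ranges over $G\cap[0,Q_i)$, the residues of $k+m$ modulo $Q_i$ are distinct. So one of them has a representative in $I_i$ of absolute value at least $(\delta Q_i-1)/2\ge\delta r_i^2-1$. It follows that
$$|\beta_{i,k}|\le(R+\|\xi\|)\,2^{i+1-\delta r_i^2}.$$
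Since $r_i\ge i$ and $|I_i|=2r_i^2+1$, we conclude that
$$\sum_{i\ge1}2^{r_i}\sum_{k\in I_i}|\beta_{i,k}|<\infty. \tag{5.1}$$

**Step 2: reduction to $\pi X$.** Put
$$\theta_i=\sum_{|k|\le r_i}\beta_{i,k}w_{s(i),k}e_{s(i),k},\qquad h_i=\pi_i\xi+\theta_i.$$
By (2.7) and (5.1), $\sum_i\|\theta_i\|<\infty$. Also $\sum_i\pi_i\xi=\xi-\pi\xi$. So $h=\sum_ih_i$ converges in $X$. By (2.4),
$$h_i=\sum_{k\in I_i}\beta_{i,k}\big(u_{i,k}-\mathbf 1_{|k|\le r_i}\,z_{s(i),k}\big).$$
By (2.4) and (2.7), $|u_{i,k}|_Y\le2^{r_i/2}$ for all $k$, and $|z_{s(i),k}|_Y\le2^{r_i/2}$ for $|k|\le r_i$. So (5.1) gives $h\in Y$.

The vector $\xi'=\xi-h=\pi\xi-\sum_i\theta_i$ belongs to $\pi X$. Write
$$\xi'=\sum_{s,k}c_{s,k}w_{s,k}e_{s,k}.$$
For $m\in G$ we have $\|\pi T^m\xi'\|_\infty\le R+|h|_Y$. The $e_{s,k+m}$-coordinate of $S^m\xi'$ is $c_{s,k}w_{s,k+m}$. Put $R'=R+|h|_Y+\|\xi'\|$. Lemma 4.1, applied with $q=k+m$, gives
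$$|c_{s,k}|\,w_{s,k+m}\le R'\qquad(s\in L,\ k\in\mathbb Z,\ m\in G,\ m>2|k|). \tag{5.2}$$

If $s\in L_-$, then $w_{s,k+m}\to\infty$ as $m\to\infty$. Hence $c_{s,k}=0$ for all $s\in L_-$ and all $k$.

**Step 3: exponential decay.** Fix $s\in L_+$ and write $c_k=c_{s,k}$. We claim that $\varphi_s(\zeta)=\sum_kc_k\zeta^k$ belongs to $\mathcal O$. We may assume that $c_{k_0}\ne0$ for some $k_0$, which we fix.

Let $|k|$ be large, and choose $\ell$ so that $P=P_\ell$ satisfies
$$P/4\le|k-k_0|<P/2.$$
Each assertion below holds as soon as $\ell$ is sufficiently large.

Since $G$ has positive lower density and $a_{\ell+1}/a_\ell\to\infty$, there exists
$$m\in G\cap[2a_\ell,\ a_{\ell+1}/2].$$
We have $|k|,|k_0|\le P$. So (5.2) applies to both $k$ and $k_0$. Moreover, $m+k$ and $m+k_0$ lie in stage $\ell$, at distance more than $P$ from its complement.

Applying (5.2) to $k_0$ gives $2^{D(m+k_0)}\le R'a_{\ell+1}/|c_{k_0}|$. Hence
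$$D(m+k_0)\le(\ell+1)^2+O(1)\le P/16.$$
Every point in a valley of stage $\ell$ is within $P/16$ of the set $\Lambda=P/2+P\mathbb Z$. Thus $\operatorname{dist}(m+k_0,\Lambda)\le P/8$. Since $\operatorname{dist}(k-k_0,P\mathbb Z)\ge P/4$, we get $\operatorname{dist}(m+k,\Lambda)\ge P/8$. Consequently
$$D(m+k)\ge P/16.$$
Applying (5.2) to $k$ now gives
$$|c_k|\le R'a_{\ell+1}2^{-P/16}\le2^{-P/32}\le2^{-|k-k_0|/16}.$$
This proves the claim.

**Step 4: conclusion.** By (2.4),
$$\xi=\sum_{s\in L_+}\varphi_s\cdot x_s-\sum_{s\in L_+}\sum_kc_{s,k}z_{s,k}+h.$$
By (2.8), both $\|z_{s,k}\|$ and $|z_{s,k}|_Y$ are at most $|k|$. Since $L_+$ is finite, Step 3 shows that the double sum converges and belongs to $Y$. ∎

## 6. Proof of Theorems A and B

For $\psi=\sum_nc_n\zeta^n\in\mathcal O$, Lemma 4.2 shows that the series
$$f_\psi=\sum_{n\in\mathbb Z}c_n\,f\circ T^n$$
converges absolutely in $X^*$. The map $\psi\mapsto f_\psi$ is linear.

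**Lemma 6.1.** *Let $\varphi,\psi\in\mathcal O$.*

(a) *If $h\in Y$, then $\sup_{m\in\mathbb Z}|f_\psi(T^mh)|<\infty$.*

(b) *For all $s\in L$ and $m\in\mathbb Z$, we have $f_\psi\big(T^m(\varphi\cdot x_s)\big)=f_{\psi\varphi}(x_{s,m})$.*

(c) *If $\psi\ne0$, then $f_\psi\ne0$.*

*Proof.* Write $\psi=\sum_nc_n\zeta^n$ and $\varphi=\sum_kc'_k\zeta^k$.

(a) We have $|f_\psi(T^mh)|\le|h|_Y\sum_n|c_n|$.

(b) Both sides equal $\sum_{n,k}c_nc'_k\,f(x_{s,m+n+k})$. This double series converges absolutely by (4.1).

(c) Put $\alpha_n=f(x_{s_0,n})$. Then $\alpha_0=1$, $|\alpha_n|\le1+|n|$, and $\alpha_n=0$ whenever $\sigma_{s_0}n<0$. So $\Gamma(\zeta)=\sum_n\alpha_n\zeta^{-n}$ is a non-zero holomorphic function on $\{|\zeta|>1\}$ if $\sigma_{s_0}=1$, and on $\{|\zeta|<1\}$ if $\sigma_{s_0}=-1$.

In either case, $\psi$ and $\Gamma$ converge absolutely on a common non-empty open annulus. On that annulus,
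$$\psi(\zeta)\Gamma(\zeta)=\sum_m\Big(\sum_nc_n\alpha_{n+m}\Big)\zeta^{-m}=\sum_mf_\psi(x_{s_0,m})\,\zeta^{-m}.$$
If $f_\psi=0$, then $\psi\Gamma=0$, and the identity theorem gives $\psi=0$. ∎

*Proof of Theorem B.* By Lemma 2.2, §2.5 and Proposition 3.1, it remains to consider $T^{\oplus n}$ for $n>d_+$. In this case $L_+$ is finite.

Let $\xi_1,\dots,\xi_n$ be frequently hypercyclic vectors for $T$. Each of their orbits visits the unit ball on a set of positive lower density. By Proposition 5.1,
$$\xi_p=\sum_{s\in L_+}\varphi_{p,s}\cdot x_s+h_p\qquad(1\le p\le n),$$
with $\varphi_{p,s}\in\mathcal O$ and $h_p\in Y$.

Since $n>|L_+|$, the $n$ rows $(\varphi_{p,s})_{s\in L_+}$ are linearly dependent over the field of fractions of $\mathcal O$. Clearing denominators, we find $\psi_1,\dots,\psi_n\in\mathcal O$, not all zero, such that
$$\sum_{p=1}^n\psi_p\varphi_{p,s}=0\qquad(s\in L_+).$$
If $L_+$ is empty, take all $\psi_p=1$.

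By Lemma 6.1(c), the functional $\Phi=f_{\psi_1}\oplus\dots\oplus f_{\psi_n}$ on $X^n$ is continuous and non-zero. By Lemma 6.1(b),
$$\Phi(T^m\xi_1,\dots,T^m\xi_n)=\sum_{s\in L_+}f_{\sum_p\psi_p\varphi_{p,s}}(x_{s,m})+\sum_pf_{\psi_p}(T^mh_p)=\sum_pf_{\psi_p}(T^mh_p).$$
By Lemma 6.1(a), this is bounded in $m$. A non-zero continuous functional is unbounded on every dense set. Hence $(\xi_1,\dots,\xi_n)$ is not hypercyclic for $T^{\oplus n}$.

Finally, every coordinate of a frequently hypercyclic vector for $T^{\oplus n}$ is frequently hypercyclic for $T$. So $T^{\oplus n}$ has no frequently hypercyclic vector. ∎

Theorem A follows by taking $X=\ell^2$, $d_+=1$ and $d_-=0$.

## 7. Ergodic operators: proof of Theorem C

We use the Baire category theorem in a space of invariant measures, a method applied in linear dynamics by Grivaux and Matheron [8].

For $p=1,2$, let $T_p$ act on $X_p$ and have an ergodic invariant probability measure $\mu_p$ with full support. Put $Z=X_1\times X_2$ and $U=T_1\oplus T_2$. The Borel probability measures on $Z$ form a Polish space under weak convergence. Let $\mathcal E$ be the subset of ergodic $U$-invariant measures. It contains the Dirac mass at $0$.

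*The set $\mathcal E$ is a $G_\delta$ set, and hence a Baire space.* Invariance is a closed condition. Choose a countable family of bounded continuous real functions on $Z$ that is dense in real $L^2(\lambda)$ for every probability measure $\lambda$. For instance, embed $Z$ in the Hilbert cube and restrict a uniformly dense sequence of continuous functions on the cube. By the mean ergodic theorem, an invariant measure $\lambda$ is ergodic if and only if
$$\liminf_{N\to\infty}\operatorname{Var}_\lambda\Big(\frac1N\sum_{n<N}F\circ U^n\Big)=0$$
for each $F$ in the family. Each variance is continuous in $\lambda$, so this is a $G_\delta$ condition.

For a non-empty open set $W\subset Z$, the set $\mathcal E_W=\{\lambda\in\mathcal E:\lambda(W)>0\}$ is open in $\mathcal E$. We show that it is dense.

Fix $\lambda\in\mathcal E$. For $\varepsilon>0$, define
$$\Theta_\varepsilon:Z\times X_1\times X_2\to Z,\qquad \Theta_\varepsilon(z,\xi_1,\xi_2)=z+\varepsilon(\xi_1,\xi_2).$$
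By linearity, this map intertwines $U\times T_1\times T_2$ with $U$. Since $\mu_1\otimes\mu_2$ has full support, Fubini's theorem gives
$$(\lambda\otimes\mu_1\otimes\mu_2)(\Theta_\varepsilon^{-1}W)>0.$$
The measures $\lambda,\mu_1,\mu_2$ are ergodic, so almost every ergodic component of their product has these same three marginals. We can therefore choose an ergodic component $\kappa_\varepsilon$ with these marginals and with $\kappa_\varepsilon(\Theta_\varepsilon^{-1}W)>0$. Its image $\lambda_\varepsilon$ under $\Theta_\varepsilon$ belongs to $\mathcal E_W$.

For every bounded Lipschitz function $F$ on $Z$,
$$\Big|\int F\,d\lambda_\varepsilon-\int F\,d\lambda\Big|\le C_F\sum_{p=1}^2\int\min\{1,\varepsilon\|\xi\|\}\,d\mu_p(\xi)\longrightarrow0\qquad(\varepsilon\to0).$$
Thus $\lambda_\varepsilon\to\lambda$ weakly, and $\mathcal E_W$ is dense.

By Baire's theorem, some measure belongs to $\mathcal E_W$ for every $W$ in a countable base of non-empty open sets. This measure is ergodic and has full support. ∎

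In particular, the operators of Theorem B with $d_+<\infty$ have no ergodic measure with full support.
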